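\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem*{theoD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\V}{\mathbb V}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\HH}{\mathbf H}
\newcommand{\Mb}{\overline M}
\newcommand{\Pb}{\overline P}
\newcommand{\Yb}{\overline Y}
\newcommand{\Eb}{\overline E}
\newcommand{\sS}{\mathsf S}
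\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}

\title[An algebraic cycle for a Saito--Kurokawa lift]{An algebraic cycle for a Saito--Kurokawa lift and the cohomology of moduli of pointed hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Tate conjecture predicts that Saito-Kurokawa lifts are induced by algebraic correspondences. We construct such a correspondence for Igusa's cusp form $\chi_5$. It is an explicit sevenfold in $\overline M_{2,4}[2]\times\overline M_{1,7}[2]$ which carries $\chi_5$ to a nonzero multiple of the newform of weight $8$ and level $2$. It belongs to a family of correspondences, coming from quadratic reciprocity, between hyperelliptic curves of genus $g$ with $2h+2$ points and hyperelliptic curves of genus $h$ with $2g+2$ points. For the compactified moduli spaces of hyperelliptic curves of any genus with ordered branch points and at most five marked points, we deduce the generalized Hodge conjecture, and the Tate conjecture for all their products. Using minimally weighted pointed curves, we also express the Hodge-Deligne polynomials of these moduli spaces through local systems in genus one and two, for every genus with at most seven marked points and for genus two with any number of marked points.
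\end{abstract}
\maketitle

\section{Introduction}\label{S1}

A lift of modular forms causes one Galois representation to occur in the cohomology of two different moduli spaces, and by the Tate conjecture an algebraic cycle on the product should account for it. Few such cycles are known. For the Jacquet-Langlands correspondence, Ichino and Prasanna \cite{IP} produced Hodge classes whose algebraicity is open. For Siegel cusp forms of degree two and weight $3$, there are examples in which a Siegel modular threefold is related by explicit equations to a fibered product of elliptic surfaces \cite{vGN,HSGS}.

Let $F$ be a Saito-Kurokawa lift of weight $k>3$, coming from an elliptic cusp form $f$ of weight $2k-2$. With suitable level structures, $F$ defines a holomorphic form of top degree on the moduli space of genus two curves with $2k-6$ points, and $f$ defines one on the moduli space of genus one curves with $2k-3$ points. In level one, the first example is Igusa's form $\chi_{10}$. Payne \cite{Pay} lists the predicted cycle on $\Mb_{2,14}\times\Mb_{1,17}$ among the open cases of the Hodge and Tate conjectures for moduli of curves. We know of no earlier construction of such a cycle for any Saito-Kurokawa lift of weight greater than $3$.

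In this paper, we construct the cycle for the square root $\chi_5$ of $\chi_{10}$. We do not obtain the cycle for $\chi_{10}$ itself. The construction works for hyperelliptic curves of every genus, and we use it to prove the Hodge and Tate conjectures for an infinite collection of moduli spaces.

For $g\ge1$ and $n\ge0$, let $P_{g,n}$ be the coarse moduli space of double covers $C\to\PP^1$ of genus $g$ with ordered branch points, together with $n$ points of $C$ whose images are distinct from each other and from the branch points. It is a finite \'etale cover of $M_{0,2g+2+n}$. We write $\Pb_{g,n}$ for the normalization of $\Mb_{0,2g+2+n}$ in it, which is its compactification by admissible covers. Let $\Mb_{g,n}[2]$ be the normalization of the coarse space $\Mb_{g,n}$ in the moduli space of pointed curves with a full level two structure. There are birational morphisms
\begin{equation}\label{bir}
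\Pb_{2,n}\longrightarrow\Mb_{2,n}[2],\qquad \Pb_{1,n}\longrightarrow\Mb_{1,n+1}[2].
\end{equation}

\subsection{Exchanging branch points and marked points}
Let $\phi$ and $\psi$ be monic polynomials of degrees $2g+2$ and $2h+2$. The product of the values of $\phi$ at the roots of $\psi$ equals the product of the values of $\psi$ at the roots of $\phi$. Points of the curve $w^2=\phi(z)$ over the roots of $\psi$ determine a square root of this number, and so do points of the curve $w^2=\psi(z)$ over the roots of $\phi$. Asking the two square roots to agree defines a correspondence.

For even $n>0$, let $H^*(\Pb_{g,n})^-$ be the subspace on which each of the $n$ involutions that replace one marked point by its conjugate acts as $-1$.

\begin{theoA}[Theorem \ref{recip}]
For $g,h\ge1$, there is an irreducible subvariety $Z_{g,h}$ of $\Pb_{g,2h+2}\times\Pb_{h,2g+2}$, defined over $\Q$ and finite over both factors, which induces an isomorphism
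\[H^*(\Pb_{g,2h+2})^-\cong H^*(\Pb_{h,2g+2})^-.\]
\end{theoA}

The proof is elementary. Over finite fields, the symmetry of the resultant is the quadratic reciprocity law, and the resulting symmetry of character sums is familiar from the theory of multiple Dirichlet series. See Diaconu-Pa\c{s}ol \cite{DP}, and Bergstr\"om \cite{Ber} for point counts of pointed hyperelliptic curves by such sums. Quotients of products of double covers by even sign changes are also well known, for example from \cite{CH}. What we add is that the symmetry is realized by a cycle, and that for $h=1$ this cycle accounts for all the odd degree cohomology.

\subsection{The Saito-Kurokawa lift of weight five}
The product $\chi_5$ of the ten even theta constants is a cusp form of weight $5$ for the principal congruence subgroup $\Gamma_2[2]\subset\mathrm{Sp}_4(\Z)$ \cite{Igu}. It is the Saito-Kurokawa lift of the newform
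\[f_8(\tau)=\eta(\tau)^8\eta(2\tau)^8\in S_8(\Gamma_0(2));\]
see \cite{Maa,BFG}. These cusp forms define holomorphic $7$-forms $\Omega_{\chi_5}$ on $\Mb_{2,4}[2]$ and $\Omega_{f_8}$ on $\Mb_{1,7}[2]$ (\S\ref{S6}).

\begin{theoB}[Theorem \ref{SK}]
Let $Z\subset\Mb_{2,4}[2]\times\Mb_{1,7}[2]$ be the image of $Z_{2,1}$. On each factor, $H^{7,0}\oplus H^{0,7}$ is the complexification of a rational Hodge substructure of rank $4$. The cycle $Z$ induces an isomorphism between these two Hodge structures, and
\[Z_*\Omega_{\chi_5}=c\,\Omega_{f_8}\qquad\text{with } c\ne0.\]
\end{theoB}

The same construction does not reach $\chi_{10}$, because it exchanges $\Pb_{2,14}$ with the genus six space $\Pb_{6,6}$.

\subsection{The Hodge and Tate conjectures}
We say that a projective variety with quotient singularities is \emph{of elliptic type} if it is the image, under a morphism, of some $\Pb_{g,n}$ with $g=1$ or $n\le5$. By \eqref{bir}, examples are $\Mb_{1,n}[2]$ for all $n$ and $\Mb_{2,n}[2]$ for $n\le5$. So are the quotients of the latter which compactify the moduli spaces of pointed spin curves and Prym curves of genus two.

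\begin{theoC}[Corollaries \ref{Hodge} and \ref{Tate}]
If $X$ is of elliptic type, then its even degree cohomology is spanned by algebraic cycle classes, and the generalized Hodge conjecture holds for $X$. The Tate conjecture holds for every finite product of varieties of elliptic type.
\end{theoC}

The statement about products involves classes that have no counterpart on a single factor. Indeed $h^{2g+3,0}(\Pb_{g,4})=g$ for every $g$ (Corollary \ref{forms}), and $Z_{g,1}$ matches these holomorphic forms with the cusp forms of weight $2g+4$ for $\Gamma(2)$.

\subsection{Hodge-Deligne polynomials}
Write $\HH_X(u,v)$ for the Hodge-Deligne polynomial and put $x=uv$. Let $y=y(t)$ be the power series inverse to
\begin{equation}\label{change}
t=\frac{x^2e^y-x^2-e^{xy}+1}{x(x-1)}=y-\sum_{k\ge3}(x+\dots+x^{k-2})\frac{y^k}{k!}.
\end{equation}
This is the change of variables by which Kiem \cite{Kiem} compares stable and minimally weighted pointed curves; see also \cite{KSY}. Let $V$ on $M_{0,4}$ and $\V$ on $M_{0,6}$ be the first cohomology of the double cover branched at the marked points. Their even tensor powers are well defined, and we set
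\begin{equation}\label{EF}
\cE=\sum_{k\ \mathrm{even}}\HH_{M_{0,4};V^{\otimes k}}\frac{a^k}{k!},\qquad
\cF=\sum_{k\ \mathrm{even}}\HH_{M_{0,6};\V^{\otimes k}}\frac{a^k}{k!}.
\end{equation}
Subscripts $+$ and $-$ denote the even and odd parts of a series in the variable $a$, and $\cE'=d\cE/da$. Put
\[C(b)=\frac{x-1}{x-e^{(x-1)b}},\qquad K=e^{-2a+(x-2)b}C(a+b),\qquad \cG=e^{(x-3)b}\cE+3e^{(x-2)b}K_+,\]
and define three series in $a$ and $b$ by
\begin{equation}\label{Ld}
\begin{aligned}
\cL_2={}&C(b)-1,\qquad\qquad \cL_4=C(b)^4\,\cG,\\
\cL_6={}&C(b)^6\Big[e^{(x-5)b}\cF+15e^{(x-4)b}\big((x-3)\cE K_++\cE'K_-\big)+45e^{(x-3)b}\big((x-2)K_+^2-K_-^2\big)\\
&\qquad\quad+15e^{(x-2)b}\big(e^{(x+1)a}K^3\big)_++10\,C(b)\,\cG^2\Big].
\end{aligned}
\end{equation}

\begin{theoD}[Theorem \ref{HD}]
For $d=2,4,6$, let $h_d(m,r)$ be the coefficient of $\frac{s^m}{m!}\frac{t^r}{r!}$ in $\cL_d(a,b)$, where $b\pm a=y(t\pm s)$. Then for all $g\ge1$ and $n\le7$,
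\[\HH_{\Pb_{g,n}}=\HH_{\Mb_{0,2g+2+n}}+\sum_{\substack{d=2,4,6\\ d\le n}}\binom nd\,h_d(2g+2,n-d).\]
In genus two,
\[\sum_{n\ge0}\HH_{\Pb_{2,n}}\frac{t^n}{n!}=\cL_6\big(\tfrac12y(2t),\tfrac12y(2t)\big).\]
\end{theoD}

The series $\cE$ is given by \eqref{ES}, so the formula is completely explicit for $n\le5$. The series $\cF$ is governed by Siegel modular forms of level two, for which we refer to Bergstr\"om-Faber-van der Geer \cite{BFG} and R\"osner \cite{Ros}. None of our proofs uses their results.

\subsection*{Layout}
Section \ref{S2} contains what we need about Kuga-Sato varieties. The correspondences are constructed in \S\ref{S3}, and Theorem C is derived in \S\ref{S4}. Theorem D is proved in \S\ref{S5} and is then used in \S\ref{S6} for the proof of Theorem B.

\subsection*{Conventions}
Varieties are over $\overline\Q\subset\C$ unless a field of definition is specified, moduli spaces are coarse, and $H^*$ is rational singular cohomology. A \emph{Tate class} is an element of $H^{2c}(X,\Q_\ell(c))$ fixed by an open subgroup of the Galois group. By the Tate conjecture we mean that, for every $\ell$, all Tate classes are $\Q_\ell$-linear combinations of cycle classes. This implies the usual statement over each number field of definition.

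\section{Preliminaries}\label{S2}

\subsection{Weights}
For a variation of Hodge structure $W$ on a variety $U$, we let
\[\HH_{U;W}=\sum_{k,p,q}(-1)^k\dim\big(\mathrm{gr}_F^p\,\mathrm{gr}^W_{p+q}H^k_c(U;W)\big)u^pv^q,\qquad \HH_U=\HH_{U;\Q}.\]
This is additive in stratifications and multiplicative in exterior products.

For smooth $U$, the \emph{pure cohomology} $PH^k(U)=W_kH^k(U)$ is the image of the cohomology of any smooth compactification. It satisfies the K\"unneth formula, and it reduces to $H^0$ for an open subset of an affine space. If $D\subset U$ is smooth and closed of codimension $c$, the Gysin sequence gives an exact sequence
\begin{equation}\label{pure}
PH^{k-2c}(D)(-c)\longrightarrow PH^k(U)\longrightarrow PH^k(U\smallsetminus D)\longrightarrow0.
\end{equation}
Our use of \eqref{pure} follows the inductive method of \cite{AC,CLP}.

\subsection{Modular classes}
Let $E\to Y(4)$ be the universal elliptic curve over the connected modular curve of level $4$, which has genus $0$. Let $E^r$ be its $r$-th fibered power and $\Eb{}^r$ Deligne's smooth compactification \cite{Del}. The group $Q=\Gamma(2)/\Gamma(4)$ acts on both. Let $\varepsilon$ be the character of $\{\pm1\}^r\rtimes\mathbf S_r$ which is the product on $\{\pm1\}^r$ and the sign on $\mathbf S_r$. For $r>0$, the $\varepsilon$-part of $H^*(\Eb{}^r)$ is the parabolic cohomology of $\Sym^rV$ on $Y(4)$, by Scholl \cite[Theorem 1.2.1]{Sch}. For even $k\ge4$, put
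\[\sS_k=H^{k-1}(\Eb{}^{k-2})(\varepsilon)^Q.\]
It has Hodge types $(k-1,0)$ and $(0,k-1)$, and its $(k-1,0)$-part is $S_k(\Gamma(2))$, of dimension $k/2-2$. Since $M_{0,4}=Y(2)$ has three cusps, the Eichler-Shimura isomorphism and the Clebsch-Gordan rule give
\begin{equation}\label{ES}
\HH_{M_{0,4};V^{\otimes2j}}=c_{jj}\,x^j(x-2)-\sum_{i=0}^{j-1}c_{ij}\,x^i\Big(3+(j-i-1)(u^{2j-2i+1}+v^{2j-2i+1})\Big),
\end{equation}
where $c_{ij}=\binom{2j}i-\binom{2j}{i-1}$.

\begin{defi}
Let $U$ be a variety with quotient singularities. A class in $H^*(U)$ is \emph{modular} if it is a linear combination of cycle classes and of classes $Z_*\xi$, where $\xi\in\sS_k$ for some $k$ and $Z$ is an algebraic cycle on $\Eb{}^{k-2}\times U$.
\end{defi}

Modular classes are preserved by proper pushforward and by pullback between smooth varieties. A modular class on an open subset of $U$ extends to a modular class on $U$, by taking closures of cycles.

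\begin{lemm}\label{glue}
Let a finite group $G$ act on a smooth variety $U$, preserving each stratum of a finite stratification by smooth subvarieties $U_\alpha$, and let $\theta:G\to\{\pm1\}$ be a character. If the $\theta$-part of each $PH^*(U_\alpha)$ consists of modular classes, then so does the $\theta$-part of $PH^*(U)$.
\end{lemm}
\begin{proof}
Let $D$ be a closed stratum and let $\xi$ lie in the $\theta$-part of $PH^*(U)$. By induction on the number of strata, $\xi|_{U\smallsetminus D}$ is modular. Extend it to a modular class on $U$, and let $\xi'$ be the $\theta$-component of the extension. By \eqref{pure}, $\xi-\xi'$ is pushed forward from the $\theta$-part of $PH^*(D)$.
\end{proof}

\begin{lemm}\label{Kuga}
Every class in $PH^*(E^r)^Q$ is modular.
\end{lemm}
\begin{proof}
The cohomology sheaves of $E^r\to Y(4)$ are direct sums of Tate twists of the local systems $\Sym^iV$. By the first fundamental theorem of invariant theory for $\mathrm{SL}_2$, the inclusion of each summand is induced by a cycle on $E^i\times_{Y(4)}E^r$ which is a polynomial in the divisors $\{p_j=0\}$ and $\{p_j=p_l\}$. These cycles are $Q$-invariant. The Leray spectral sequence degenerates, since $Y(4)$ is an affine curve. Hence the cycles induce a $Q$-equivariant surjection of mixed Hodge structures onto $H^*(E^r)$ from a sum of twists of the groups
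\[H^*(E^i)(\varepsilon)=H^{*-i}(Y(4);\Sym^iV).\]
It remains surjective on pure parts and on $Q$-invariants. For $i=0$, the pure part is $H^0$. For odd $i$, there are no invariants, because $-1\in Q$ acts as $-1$. For even $i>0$, the invariant pure part is the restriction of $\sS_{i+2}$. Finally, the cycles are proper over $E^r$, so they are cycles on $\Eb{}^i\times E^r$.
\end{proof}

\subsection{Tensor products}
The following is a standard application of Ribet's results on Galois images. We include the argument, since the absence of twists in level two matters.

\begin{prop}\label{tensor}
The $\ell$-adic realization of $\sS_{k_1}\otimes\dots\otimes\sS_{k_p}$ is semisimple, and every Tate class in it is a linear combination of cycle classes on $\prod_i\Eb{}^{k_i-2}$.
\end{prop}
\begin{proof}
The group $\Gamma(2)$ is conjugate to $\Gamma_0(4)$. By \cite{Del} and the theory of newforms, as a representation of an open subgroup of $\mathrm{Gal}(\overline\Q/\Q)$,
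\[\sS_k\otimes\overline\Q_\ell=\bigoplus_f\rho_f\otimes W_f.\]
Here $f$ runs over the newforms of weight $k$, trivial character and level dividing $4$, $\rho_f$ is the associated two-dimensional representation, and $W_f$ is the multiplicity space of oldforms. The $W_f$ are pairwise non-isomorphic simple modules over the Hecke algebra of double cosets in $\mathrm{GL}_2^+(\Q)$. This algebra acts by graphs of isogenies, so every element of $\prod_f\End(W_f)$ is induced by a linear combination of algebraic cycles.

The twist of such an $f$ by a nontrivial quadratic character has level divisible by $16$ or by the square of an odd prime \cite{AL}. Thus no $f$ has complex multiplication, and no two of them are quadratic twists of each other. Consider the finitely many $f$ of weights $k_1,\dots,k_p$, and let $\mathfrak g$ be the derived Lie algebra of the Zariski closure of the image of $\bigoplus_f\rho_f$. By \cite{Rib}, $\mathfrak g$ surjects onto each $\mathfrak{sl}(\rho_f)$.

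Suppose that $\mathfrak g$ does not surject onto $\mathfrak{sl}(\rho_f)\times\mathfrak{sl}(\rho_{f'})$ for some $f\ne f'$. By Goursat's lemma, its image is the graph of a Galois equivariant isomorphism, so $\rho_{f'}\cong\rho_f\otimes\lambda$ for a character $\lambda$. The Hodge-Tate weights of the adjoint representations show that $f$ and $f'$ have the same weight, and then the determinants give $\lambda^2=1$, a contradiction. A subalgebra of a product of simple Lie algebras which surjects onto each factor and each pair of factors is the whole product. Hence every Tate class is invariant under $\prod_f\mathrm{SL}(\rho_f)$.

By the first fundamental theorem, these invariants are spanned by products of invariants in the spaces $\sS_{k_i}\otimes\sS_{k_j}$. The latter vanish for $k_i\ne k_j$. For $k_i=k_j$, Poincar\'e duality identifies them with $\prod_f\End(W_f)$, so they are algebraic. Semisimplicity holds because the $\rho_f$ are irreducible on every open subgroup.
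\end{proof}

\section{Reciprocity}\label{S3}

\subsection{The resultant modulo squares}
Let $N$ be a finite set with $|N|\ge3$. The function field $K_N$ of $M_{0,N}$ over $\Q$ is the field of $\mathrm{PGL}_2$-invariants in $\Q(z_i:i\in N)$. It is algebraically closed in the larger field because $\mathrm{PGL}_2$ is connected, so $K_N^*/K_N^{*2}$ injects into the group of square classes of $\Q(z_i)$. We write $D_I$ for the boundary divisor of $\Mb_{0,N}$ which separates $I$ from $N\smallsetminus I$. A subset of $N$ is \emph{even} if its cardinality is even.

\begin{lemm}\label{symbol}
Let $A,B\subset N$ be disjoint even subsets. There is a unique class $(A,B)\in K_N^*/K_N^{*2}$ which maps to the class of
\[R_{A,B}=\prod_{i\in A,\ j\in B}(z_j-z_i).\]
It is represented by a unit on $M_{0,N}$, and its order along $D_I$ is $|I\cap A|\cdot|I\cap B|$ modulo $2$. It is multiplicative in each variable with respect to symmetric difference, and
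\begin{equation}\label{sym}(A,B)=(B,A).\end{equation}
\end{lemm}
\begin{proof}
Divide $A$ into pairs $\{i,i'\}$ and $B$ into pairs $\{j,j'\}$. The product of the cross ratios
\[\frac{(z_j-z_i)(z_{j'}-z_{i'})}{(z_j-z_{i'})(z_{j'}-z_i)}\]
is a unit on $M_{0,N}$, and it differs from $R_{A,B}$ by the square of a product of differences. To find its order, take a general configuration and multiply the $z_i$ with $i\in I$ by a parameter tending to $0$. This arc is transversal to $D_I$, and $R_{A,B}$ vanishes on it to order $|I\cap A|\cdot|I\cap B|$. Multiplicativity is clear, and $R_{A,B}=R_{B,A}$ because $|A|\cdot|B|$ is even.
\end{proof}

The class $(A,B)$ defines an \'etale double cover $Y_{A,B}\to M_{0,N}$. Its points are configurations together with a square root of $R_{A,B}$, up to changes of coordinate. Let $\Yb_{A,B}$ be the normalization of $\Mb_{0,N}$ in it, and let $\LL_{A,B}$ be the anti-invariant part of the direct image of $\Q$ on $\Mb_{0,N}$. We call $D_I$ \emph{ramified} if $|I\cap A|\cdot|I\cap B|$ is odd. The sheaf $\LL_{A,B}$ vanishes on the ramified divisors and is a local system of rank one on their complement. Put
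\[H_N(A,B)=H^*(\Mb_{0,N};\LL_{A,B}).\]
This is $H^*(\Mb_{0,N})$ if $A$ or $B$ is empty. By \eqref{sym}, $\Yb_{A,B}=\Yb_{B,A}$ and $H_N(A,B)=H_N(B,A)$.

\subsection{The correspondence}
Write $N=A\sqcup J$ with $|A|=2g+2$ and $|J|=n$. A point of $P_{g,n}$ over a configuration $(z_i)_{i\in N}$ consists of the curve
\[w^2=\prod_{i\in A}(z-z_i)\]
and points $(z_j,w_j)$ on it for $j\in J$, up to changing the signs of all the $w_j$ at once. For even $B\subset J$, the product $\prod_{j\in B}w_j$ is a square root of $R_{A,B}$, and these products separate the points of the fiber. Therefore $P_{g,n}\to M_{0,N}$ is the Galois cover obtained by adjoining square roots of the classes $(A,B)$ for all even $B\subset J$. Decomposing by the characters of its Galois group, we get
\begin{equation}\label{decomp}
H^*(\Pb_{g,n})=\bigoplus_{B\subset J\ \mathrm{even}}H_N(A,B).
\end{equation}
For even $n>0$, the summand with $B=J$ is $H^*(\Pb_{g,n})^-$.

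The normalized space of admissible double covers \cite{HM} with marked lifts of the points in $J$ is finite over $\Mb_{0,N}$, so it equals $\Pb_{g,n}$. Stabilization gives a morphism to $\Mb_{g,n}$ when $g\ge2$. For $g=1$ we also keep the last ramification point as a marking, and get a morphism to $\Mb_{1,n+1}$. For $g\le2$, the ordering of the branch points amounts to a level two structure, together with an origin if $g=1$. By normality, we obtain the birational morphisms \eqref{bir}. All these varieties have quotient singularities, by Abhyankar's lemma.

Now let $|J|=2h+2$. We may regard $\Pb_{h,2g+2}$ as a cover of the same space $\Mb_{0,N}$, with branch points labelled by $J$ and marked points labelled by $A$. By \eqref{sym}, there are finite morphisms over $\Q$
\begin{equation}\label{qq}
\Pb_{g,2h+2}\xrightarrow{\ q\ }\Yb_{A,J}\xleftarrow{\ q'\ }\Pb_{h,2g+2},
\end{equation}
of degrees $2^{2h}$ and $2^{2g}$. Each of them records the product of the $w$-coordinates of the marked points. Let $Z_{g,h}$ be the closure of $P_{g,2h+2}\times_{Y_{A,J}}P_{h,2g+2}$.

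\begin{theo}\label{recip}
The variety $Z_{g,h}$ is irreducible, defined over $\Q$ and finite over both factors. It induces an isomorphism $H^*(\Pb_{g,2h+2})^-\to H^*(\Pb_{h,2g+2})^-$, which sends $q^*\xi$ to $2^{2h}q'^*\xi$ for $\xi\in H_N(A,J)$.
\end{theo}
\begin{proof}
The field of definition and the finiteness are clear from \eqref{qq}. Suppose that $(A,J')=(A',J)$ over $\overline\Q$, for even subsets $A'\subset A$ and $J'\subset J$. Comparing orders along $D_{\{i,j\}}$ for $i\in A$ and $j\in J$, we see that $j\in J'$ if and only if $i\in A'$. So either both subsets are empty, or $A'=A$ and $J'=J$. The function fields of the two Galois covers thus meet in that of $Y_{A,J}$, and $Z_{g,h}$ is irreducible.

The cycle $Z_{g,h}$ acts on cohomology as $q'^*q_*$, and $q_*q^*=2^{2h}$. By \eqref{decomp}, $q^*$ and $q'^*$ map $H_N(A,J)$ isomorphically onto the two spaces in the statement.
\end{proof}

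\subsection{Boundary strata}
Let $\tau$ be a stable tree with legs $N$, and let $M_\tau=\prod_vM_{0,N_v}$ be the corresponding stratum, where $N_v$ is the set of half-edges and legs at the vertex $v$. Every label in $N$ lies \emph{behind} exactly one element of $N_v$, namely the first step on the path from $v$ to it. For an even subset $A\subset N$, let $A_v\subset N_v$ consist of the elements behind which there is an odd number of labels in $A$. This is an even subset.

\begin{lemm}\label{strata}
If $A_v\cap B_v\ne\emptyset$ for some $v$, then $\LL_{A,B}$ vanishes on $M_\tau$. Otherwise its restriction to $M_\tau$ is isomorphic to the exterior product of the local systems $\LL_{A_v,B_v}$ on the $M_{0,N_v}$.
\end{lemm}
\begin{proof}
An element of $A_v\cap B_v$ is one half of an edge whose divisor is ramified, and every such edge arises in this way. This gives the first claim, and shows that in the second case both sheaves are local systems of rank one. The closure of $M_\tau$ is simply connected, so it is enough to compare their monodromies around its boundary divisors. Such a divisor is given by a vertex $v$ and a subset $I'\subset N_v$, and it is cut out transversally by $D_I$, where $I$ is the set of labels behind $I'$. Now use Lemma \ref{symbol} and the congruences $|I\cap A|\equiv|I'\cap A_v|$ and $|I\cap B|\equiv|I'\cap B_v|$ modulo $2$.
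\end{proof}

\section{Algebraic cycles}\label{S4}

Let $\widetilde M_N$ be the normalization of $\Mb_{0,N}$ in the field obtained by adjoining to $\overline\Q(M_{0,N})$ the square roots of all units of $M_{0,N}$, and let $G$ be the Galois group, which is finite. At any point of $\Mb_{0,N}$, each boundary divisor through the point has a cross ratio as a local equation. So \'etale locally the cover extracts square roots of part of a coordinate system, and $\widetilde M_N$ is smooth. The class $(A,B)$ gives a character $\theta$ of $G$, and $H_N(A,B)$ is the $\theta$-part of $H^*(\widetilde M_N)$.

\begin{theo}\label{modular}
If $|A|\le4$ or $|B|\le4$, then $H_N(A,B)$ consists of modular classes. Consequently, all the cohomology of a variety of elliptic type is modular.
\end{theo}
\begin{proof}
By \eqref{sym}, we may assume $|B|\le4$. We first consider the open double cover $Y_{A,B}$.

If $B$ is empty, then $Y_{A,B}$ consists of two copies of $M_{0,N}$. If $|B|=2$, place the points of $B$ at $0$ and $\infty$ and take square roots of the other coordinates. This shows that $Y_{A,B}$ has a finite cover whose components are open subsets of a torus. In both cases, $PH^*(Y_{A,B})=H^0(Y_{A,B})$.

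Let $|B|=4$ and $r=|N|-4$. The case $A=\emptyset$ is as above. Otherwise, take $B$ as the set of branch points. Then $Y_{A,B}$ is a finite quotient of $P_{1,r}$, and $P_{1,r}$ is the quotient by $Q$ of an open subset of $E^r$. By Lemma \ref{Kuga} and the surjectivity of restriction on pure cohomology, $PH^*(Y_{A,B})$ consists of modular classes.

Next, stratify $\widetilde M_N$ by the reduced preimages $\widetilde M_\tau$ of the $M_\tau$. The $\theta$-part of $H^*(\widetilde M_\tau)$ is $H^*(M_\tau;\LL_{A,B})$. Suppose that it is nonzero. Then it is pulled back from the \'etale double cover of $M_\tau$ defined by $\LL_{A,B}$, which by Lemma \ref{strata} is a finite quotient of $\prod_vY_{A_v,B_v}$. All $|B_v|$ are at most $4$. If $|B_v|=4$, then at any other vertex $v'$ at least three labels of $B$ lie behind the half-edge pointing to $v$, so $|B_{v'}|\le2$. Thus all factors but at most one have their pure cohomology in degree $0$, and the pure cohomology of the product is modular. Lemma \ref{glue} now proves the first statement.

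If $g=1$ or $n\le5$, the first statement applies to every summand of \eqref{decomp}. Pushing forward along $\widetilde M_N\to\Pb_{g,n}$, we find that $H^*(\Pb_{g,n})$ is modular. Finally, pushforward along a surjective morphism of projective varieties with quotient singularities is surjective on cohomology.
\end{proof}

Let $X$ be of elliptic type and let $p$ be odd. For $j\ge0$, let $H^p_j(X)\subset H^p(X)$ be the span of the images of $\sS_{p+1-2j}$ under algebraic cycles. Its Hodge types are $(p-j,j)$ and $(j,p-j)$, with $j<p/2$. These are disjoint for different $j$, so Theorem \ref{modular} gives a decomposition into rational Hodge structures
\begin{equation}\label{level}
H^p(X)=\bigoplus_jH^p_j(X).
\end{equation}

\begin{coro}\label{Hodge}
Let $X$ be of elliptic type. Its even degree cohomology is spanned by cycle classes, and the generalized Hodge conjecture holds for $X$.
\end{coro}
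\begin{proof}
The images of the $\sS_k$ have odd degree, which proves the first statement and settles the even degrees. For odd $p$, a Hodge substructure of $H^p(X)$ of coniveau at least $c$ lies in $\bigoplus_{j\ge c}H^p_j(X)$. A cycle on $\Eb{}^{k-2}\times X$ which maps $\sS_k$ to $H^{k-1+2j}(X)$ has dimension $\dim X-j$. The image of $\sS_k$ is supported on the projection of this cycle to $X$, which has codimension at least $j$.
\end{proof}

\begin{coro}\label{Tate}
The Tate conjecture holds for every finite product $X$ of varieties of elliptic type.
\end{coro}
\begin{proof}
By Theorem \ref{modular} and the K\"unneth formula, finitely many algebraic correspondences induce a surjection onto $H^*(X)$ from a direct sum of Tate twists of products $\sS_{k_1}\otimes\dots\otimes\sS_{k_p}$, with $p\ge0$. They are defined over a number field. By Proposition \ref{tensor}, the source is semisimple, so a Tate class on $X$ lifts to a Tate class in the source, and this lift is algebraic.
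\end{proof}

\section{Hodge-Deligne polynomials}\label{S5}

In this section, $N=B\sqcup A\sqcup T$, where $|B|=d\in\{2,4,6\}$, $|A|=m$ is even and $|T|=r$. For $d=2$ we require $m+r\ge1$. Let $\Mb_{0,B|A\sqcup T}$ be the Hassett space \cite{Has} in which the points of $B$ have weight $1$ and the remaining \emph{light} points have very small weight. By Lemma \ref{symbol}, the class $(A,B)$ is unramified where two light points coincide. It therefore defines a local system off the ramified boundary divisors, and we denote its extension by zero by $\LL_{A,B}$ again. A node of a ramified divisor has points of $B$ on both sides, so it survives under the reduction morphism $\Mb_{0,N}\to\Mb_{0,B|A\sqcup T}$. Hence this morphism pulls $\LL_{A,B}$ back to $\LL_{A,B}$. Put
\[\cH_d(s,t)=\sum_{m,r}\HH_{\Mb_{0,N};\LL_{A,B}}\frac{s^m}{m!}\frac{t^r}{r!},\qquad
\cL_d(a,b)=\sum_{m,r}\HH_{\Mb_{0,B|A\sqcup T};\LL_{A,B}}\frac{a^m}{m!}\frac{b^r}{r!}.\]
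We show below that this $\cL_d$ is the series in \eqref{Ld}.

\subsection{Reduction to light points}
We need two known series. First,
\begin{equation}\label{tails}
t+\sum_{k\ge2}\HH_{\Mb_{0,k+1}}\frac{t^k}{k!}=e^{y(t)}-1,
\end{equation}
with $y(t)$ as in \eqref{change}. This is Manin's formula \cite{Man}, in the form given in \cite[Remark 3.4]{Kiem}. Second, the Losev-Manin spaces $L_k$ of chains with $k$ light points \cite{LM}, with $L_0$ a point, satisfy $\sum_k\HH_{L_k}b^k/k!=C(b)$ \cite[Corollary 4.8]{Kiem}. The next proposition adapts the stratification by rational tails of \cite{KSY} and \cite[Proposition 3.7]{Kiem} to the coefficients $\LL_{A,B}$.

\begin{prop}\label{signed}
We have $\cH_d(s,t)=\cL_d(a,b)$, where $b+a=y(t+s)$ and $b-a=y(t-s)$.
\end{prop}
\begin{proof}
Let $U_{A,T}\subset\Mb_{0,B|A\sqcup T}$ be the open set where the light points are distinct, and let $\cU$ be the generating function of the polynomials $\HH_{U_{A,T};\LL_{A,B}}$, formed in the same way as $\cL_d$. Fix a partition of $A\sqcup T$ into blocks. Let $A'$ be the set of blocks containing an odd number of elements of $A$, and $T'$ the set of the other blocks. The locus where the light points coincide exactly according to this partition is isomorphic to $U_{A',T'}$. Its preimage in $\Mb_{0,N}$ is the product of $U_{A',T'}$ with one factor $\Mb_{0,k+1}$ for each block of size $k\ge2$. By Lemma \ref{strata}, on each boundary stratum of $U_{A',T'}$ the sheaf $\LL_{A,B}$ restricts to $\LL_{A',B}$.

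Summing over the partitions and using \eqref{tails}, we obtain
\[\cL_d(a,b)=\cU\Big(\frac{e^{b+a}-e^{b-a}}2,\ \frac{e^{b+a}+e^{b-a}}2-1\Big),\]
and the same expression for $\cH_d(s,t)$ with $y(t\pm s)$ in place of $b\pm a$.
\end{proof}

\subsection{The sum over trees}
\begin{prop}\label{trees}
The series $\cL_2$, $\cL_4$ and $\cL_6$ are given by \eqref{Ld}.
\end{prop}
\begin{proof}
Stratify the Hassett space by dual trees, allowing light points to coincide. Each stratum is a product of smooth factors, one for each component. It contains a stratum of $\Mb_{0,N}$ as a dense open subset, so Lemma \ref{strata} describes $\LL_{A,B}$ on it.

\emph{Chains.} Consider a chain of components, each having two special points besides its light points, with an odd number of points of $B$ at or beyond each end. If $\LL_{A,B}$ is nonzero on the stratum, then there is an even number of points of $A$ on each side of every node of the chain. A component with $k$ light points contributes the torus $\Gm^k/\Gm$. If it carries a point of $A$, the local system on this torus is nontrivial, so its cohomology vanishes. Hence only points of $T$ occur, and such chains contribute $C(b)$. For $d=2$ the whole curve is such a chain, and it is nonempty, so $\cL_2=C(b)-1$. If instead there is an even number of points of $B$ beyond each end, the local system is trivial on all components of the chain, and the contribution is $C(a+b)$.

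Let $d\ge4$, and consider the fiber over a stratum $M_\tau$ of the morphism to $\Mb_{0,B}$ which forgets the light points. The light points lie on the components of $\tau$, or on chains inserted at its edges and legs. Call an edge, half-edge or leg \emph{odd} or \emph{even} according to the parity of the number of points of $B$ behind it. The legs are odd and give the factor $C(b)^d$, which we omit from now on. An even edge gives $C(a+b)$. An odd edge gives $C(b)$, and forces the number of points of $A$ on each side to be even.

\emph{Vertices.} At a vertex of valency $\nu$, the points of $T$ contribute $e^{(x+1-\nu)b}$. Let $O$ be the set of its odd half-edges and legs, and let $O'$ be the set of its even half-edges. Suppose that $O\ne\emptyset$. Let $\kappa$ be the rank one local system of the double cover branched at $O$, and let $V_O$ be the first cohomology of this cover. By Lemma \ref{strata}, the local system at the vertex has a tensor factor $\kappa$ for each point of $A$ on the component, and a factor $\kappa_p^{\otimes m_p}$ for each $p\in O'$, where $m_p$ points of $A$ lie behind $p$. The total number of factors is even, so the choice of an equation for the cover does not matter.

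The compactly supported cohomology of $\kappa$ on the punctured component has the class $-V_O-\sum_{p\in O'}\kappa_p$ in the Grothendieck group. A term $-\kappa_p$ has the effect of raising $m_p$ by one, with a sign. So we may let each point of $A$ on the component contribute $-V_O$, provided that we multiply the series of the branch behind each $p\in O'$ by $e^{-a}$.

If $(|O|,|O'|)=(2,1)$, then $V_O=0$ and the vertex has no moduli, so it contributes $e^{-a+(x-2)b}$. Together with its even edge and the extra factor $e^{-a}$ from the neighboring vertex, such a branch contributes $K$.

\emph{The case $d=4$.} The open stratum gives $e^{(x-3)b}\cE$. Each of the three boundary points gives the even part of $e^{(x-2)b}K$. The sum is $\cG$.

\emph{The case $d=6$.} The trees with an odd edge make up ten disjoint divisors $\Mb_{0,4}\times\Mb_{0,4}$, each of which gives $C(b)\cG^2$. Every other tree has a central vertex with $0$, $1$, $2$ or $3$ branches of the kind just considered, and there are $1$, $15$, $45$ and $15$ such trees respectively.
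\begin{enumerate}[label=(\roman*)]
\item With no branch, we get $e^{(x-5)b}\cF$.
\item With one branch, attached at $p$, we project the vertex factor $M_{0,5}$ to $M_{0,4}$ by forgetting $p$. The fiber contributes $x-3$ if the exponent of $\kappa_p$ is even, and $-V$ if it is odd. We get $e^{(x-4)b}\big((x-3)\cE K_++\cE'K_-\big)$.
\item With two branches, attached at $p$ and $p'$, we have $V_O=0$, and the exponents of $\kappa_p$ and $\kappa_{p'}$ have the same parity. The vertex factor is $\Gm\smallsetminus\{1\}$. Its Hodge-Deligne polynomial is $x-2$ with constant coefficients, and $-1$ with coefficients in the Kummer sheaf $\kappa_p\otimes\kappa_{p'}$. We get $e^{(x-3)b}\big((x-2)K_+^2-K_-^2\big)$.
\item With three branches, $O$ is empty and the local system at the center is trivial. A point of $A$ on it contributes $x-2=(x+1)-3$, and the term $-3$ is absorbed in the three factors $K$. We get $e^{(x-2)b}\big(e^{(x+1)a}K^3\big)_+$.
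\end{enumerate}
Adding these terms gives $\cL_6$.
\end{proof}

\begin{theo}\label{HD}
The coefficient $h_d(m,r)$ of Theorem D is the Hodge-Deligne polynomial of $H_N(A,B)$, and both formulas of Theorem D hold.
\end{theo}
\begin{proof}
The first statement combines Propositions \ref{signed} and \ref{trees}. For $n\le7$, every nonempty $B$ in \eqref{decomp} has $2$, $4$ or $6$ elements, which gives the first formula. For $g=2$, we use \eqref{sym} to let the six branch points play the role of $B$. Then \eqref{decomp} gives
\[\HH_{\Pb_{2,n}}=\sum_{m\ \mathrm{even}}\binom nm h_6(m,n-m),\]
whose generating function is $\cH_6(t,t)$. For $s=t$, we have $a=b=\frac12y(2t)$.
\end{proof}

\subsection{Holomorphic forms and examples}
\begin{coro}\label{forms}
Let $n\le5$ and $p>0$. Then $h^{p,0}(\Pb_{g,n})$ equals $g\binom n4$ for $p=2g+3$, and vanishes otherwise. Each summand of \eqref{decomp} with $|B|=4$ contributes $g$.
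\end{coro}
\begin{proof}
Set $v=0$, so that $x=0$. Then $y(t)=t$, $C(b)=e^b$ and $K=e^{-a-b}$. By \eqref{ES},
\[\cH_2(s,t)=e^t-1,\qquad \cH_4(s,t)=e^t\Big(1-\sum_{g\ge1}g\,u^{2g+3}\frac{s^{2g+2}}{(2g+2)!}\Big).\]
Since $\Mb_{0,N}$ is rational and $H^*(\Pb_{g,n})$ is pure, the claim follows.
\end{proof}

\begin{exam}
The coefficients of $t^k/k!$ in $y(t)$, for $k=1,\dots,6$, are
\[1,\quad 0,\quad x,\quad x+x^2,\quad x+11x^2+x^3,\quad x+36x^2+36x^3+x^4.\]
Substitution gives $h_4(2,0)=h_2(4,0)=x+x^2$, as \eqref{sym} requires, and
\begin{align*}
h_4(4,0)&=x+15x^2+15x^3+x^4-(u^5+v^5),\\
h_4(6,0)&=x+65x^2+674x^3+674x^4+65x^5+x^6-25x(u^5+v^5)-2(u^7+v^7).
\end{align*}
Both polynomials satisfy Poincar\'e duality. The last one shows that the only nonzero odd Betti number of $\Pb_{2,4}$ is $b_7=54$.
\end{exam}

\section{The Saito-Kurokawa correspondence}\label{S6}

We first define the two holomorphic forms. Recall that a square integrable holomorphic form of top degree on a smooth variety extends holomorphically to every smooth compactification. Also, $H^{7,0}$ is a birational invariant of projective varieties with quotient singularities, so we may pass freely between the two sides of \eqref{bir}.

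Let $\mathfrak H_2$ be the Siegel upper half space. On $\mathfrak H_2\times\C^2\times\C^2$, the form
\[\chi_5(\tau)\,d\tau_{11}\wedge d\tau_{12}\wedge d\tau_{22}\wedge d\zeta_1\wedge d\zeta_2\wedge d\zeta_1'\wedge d\zeta_2'\]
is invariant under $\Gamma_2[2]\ltimes(\Z^4\times\Z^4)$. Its square integral over the quotient is a constant multiple of the Petersson norm of $\chi_5$, which is finite. We define $\Omega_{\chi_5}$ as its pullback to $P_{2,4}$ under the Abel-Jacobi map
\begin{equation}\label{AJ}
(C,p_1,\dots,p_4)\longmapsto\big(\mathrm{Jac}\,C,\ p_1+p_2-K_C,\ p_3+p_4-K_C\big).
\end{equation}
This map is dominant and generically finite, so $\Omega_{\chi_5}$ is a nonzero element of $H^{7,0}(\Pb_{2,4})$.

A point of $P_{1,6}$ is an elliptic curve $\C/(\Z+\Z\tau)$, whose four ramification points we order as $\tau/2$, $(\tau+1)/2$, $1/2$, $0$, together with six points $\zeta_1,\dots,\zeta_6$. For $f\in S_8(\Gamma(2))$, we let
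\[\Omega_f=f(\tau)\,d\tau\wedge d\zeta_1\wedge\dots\wedge d\zeta_6.\]
It is square integrable as well. Conversely, a holomorphic $7$-form on a smooth model of $P_{1,6}$ pulls back to a $Q$-invariant form on $\Eb{}^6$. Its coefficient is constant on the compact fibers, and is a cusp form by square integrability. So $f\mapsto\Omega_f$ identifies the two-dimensional space $S_8(\Gamma(2))$ with $H^{7,0}(\Pb_{1,6})$.

\begin{theo}\label{SK}
Let $Z$ be the image of $Z_{2,1}$ in $\Mb_{2,4}[2]\times\Mb_{1,7}[2]$. For each of the two factors, $H^{7,0}\oplus H^{0,7}$ is the complexification of a rational Hodge structure of rank $4$, and $Z_*$ is an isomorphism between them. Moreover $Z_*\Omega_{\chi_5}=c\,\Omega_{f_8}$ for some $c\ne0$.
\end{theo}
\begin{proof}
The Hodge structures are the summands $H^7_0$ in \eqref{level}, and the morphisms \eqref{bir} identify them with $H^7_0(\Pb_{2,4})$ and $H^7_0(\Pb_{1,6})$. So it suffices to consider $Z_{2,1}$.

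By Corollary \ref{forms}, $H^{7,0}(\Pb_{2,4})$ has dimension $2$ and lies in the complexification of $H^*(\Pb_{2,4})^-$. Each $\Omega_f$ changes sign under $\zeta_i\mapsto-\zeta_i$, so $H^{7,0}(\Pb_{1,6})$ lies in the complexification of $H^*(\Pb_{1,6})^-$. Theorem \ref{recip} now gives the isomorphism. In the notation of \eqref{qq}, it also gives a form $\omega$ on $\Yb_{A,J}$ and a nonzero $f\in S_8(\Gamma(2))$ with
\[\Omega_{\chi_5}=q^*\omega,\qquad \Omega_f=q'^*\omega,\qquad (Z_{2,1})_*\Omega_{\chi_5}=4\,\Omega_f.\]

It remains to identify $f$. Exchange the first two labels of $J$. On $P_{2,4}$ this exchanges $p_1$ and $p_2$, and on $P_{1,6}$ it exchanges the first two ramification points. In both cases, the product of the $w$-coordinates of the marked points is unchanged. Hence the two involutions induce the same involution of $Y_{A,J}$. By \eqref{AJ}, the first one fixes $\Omega_{\chi_5}$, so the second one fixes $\Omega_f$. The second involution is induced by $\tau\mapsto\tau+1$, and therefore $f(\tau+1)=f(\tau)$. This translation and $\Gamma(2)$ generate $\Gamma_0(2)$. Since $S_8(\Gamma_0(2))$ is spanned by $f_8$, the form $f$ is a nonzero multiple of $f_8$.
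\end{proof}

\end{document}
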